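# Elliptic subgroups of surface homeomorphism groups and bounded deviation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a closed orientable surface of genus at least one. We prove that a subgroup of $\mathrm{Homeo}(S)$ has bounded orbits in the fine curve graph if and only if a subgroup of finite index has bounded deviation from a simple closed curve. This extends a theorem of Guihéneuf and Militon from one homeomorphism of the torus to arbitrary groups of homeomorphisms in every positive genus. It also completes the classification of homeomorphisms isotopic to the identity as hyperbolic, parabolic or elliptic in genus at least two.

## 1. Introduction

Let $S$ be a closed connected orientable surface of genus at least $1$. A *curve* is a non-contractible topological simple closed curve. The *fine curve graph* $\mathcal C^\dagger(S)$ has the curves as vertices. Two curves are adjacent if they are disjoint or, on the torus, if they meet in at most one point. This graph is connected and Gromov hyperbolic [BHW, BHMMW].

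A homeomorphism is *hyperbolic* if it has positive asymptotic translation length on $\mathcal C^\dagger(S)$, *elliptic* if it has bounded orbits, and *parabolic* otherwise. We write $\mathrm{Homeo}_0(S)$ for the group of homeomorphisms isotopic to the identity.

### Previous results

* An element of $\mathrm{Homeo}_0(\mathbb T^2)$ is hyperbolic if and only if its rotation set has nonempty interior (Bowden, Hensel, Mann, Militon and Webb [BHMMW]).
* Elliptic homeomorphisms of the torus are characterised by bounded deviation in a rational direction (Guihéneuf and Militon [GM1]).
* In genus at least $2$, an element of $\mathrm{Homeo}_0(S)$ is hyperbolic if and only if its ergodic homological rotation set has nonempty interior (Guihéneuf and Militon [GM2]).
* In genus at least $2$, sufficient conditions are known for $f\in\mathrm{Homeo}_0(S)$ to be elliptic. Bounded deviation from a simple closed geodesic suffices [GM2, Lemma 18]. Guihéneuf and Tal [GT1, GT2] prove bounded deviation, hence ellipticity, when one of the classes of ergodic measures of positive rotation speed does not fill $S$. Their criterion does not apply when all rotation speeds vanish.

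To my knowledge, no characterisation of ellipticity was known in genus at least $2$, and no characterisation of subgroups with bounded orbits was known in any genus. This paper gives both.

### New results

Give $S$ a hyperbolic metric, or identify it with $\mathbb R^2/\mathbb Z^2$. Let $(X,d)$ be the universal cover and $\Gamma$ the deck group. A *reference geodesic* is a simple closed geodesic, required on the torus to pass through $0$. Every curve is isotopic to exactly one reference geodesic.

Let $\delta$ be a reference geodesic. Its lifts to $X$ are the *$\delta$-lines*. The closures of the components of the complement of their union are the *$\delta$-regions*. The dual tree has a vertex for each region and an edge of length $1$ for each line. Map each line to the midpoint of its edge, and the interior of each region to its vertex. Let $d_\delta$ be the resulting pseudometric on $X$. Up to an error of $1$, $d_\delta(x,y)$ is the number of $\delta$-lines separating $x$ from $y$.

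The *width* $w_\delta(E)$ of a set $E\subset X$ is its $d_\delta$-diameter. For a curve $\beta$, let $w_\delta(\beta)\in[0,\infty]$ be the width of any lift of $\beta$.

**Definition.** A group $G\le\mathrm{Homeo}(S)$ has *bounded deviation from $\delta$* if it preserves the isotopy class of $\delta$ and $\sup_{g\in G}w_\delta(g\delta)<\infty$.

**Theorem A.** *Let $G$ be any subgroup of $\mathrm{Homeo}(S)$. The following are equivalent.*

1. *$G$ has bounded orbits in $\mathcal C^\dagger(S)$.*
2. *Some finite-index subgroup $G_0\le G$ has bounded deviation from some reference geodesic.*

*In (2), one can choose $G_0$ to contain $G\cap\mathrm{Homeo}_0(S)$.*

The new implication is (1)$\Rightarrow$(2). There is no assumption on isotopy classes, and $G$ need not be countable. Passing to finite index is necessary, as the rotation of order four of the torus shows.

In genus at least $2$, each $g\in\mathrm{Homeo}_0(S)$ has a *canonical lift* $\tilde g$, which commutes with $\Gamma$ and fixes the circle at infinity pointwise.

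**Corollary B.**

1. *In genus at least $2$, a group $G\le\mathrm{Homeo}_0(S)$ has bounded orbits if and only if there is a simple closed geodesic $\delta$ with*
$$\sup_{g\in G}\ \sup_{x\in X}\ d_\delta(x,\tilde gx)<\infty .$$
2. *A group $G\le\mathrm{Homeo}(\mathbb T^2)$ has bounded orbits if and only if there are $v\in\mathbb Z^2\setminus\{0\}$ and a finite-index subgroup $G_0$ such that the functions $x\mapsto\langle\tilde gx-x,v\rangle$, for lifts $\tilde g$ of elements of $G_0$, have uniformly bounded oscillation. If $G\le\mathrm{Homeo}_0(\mathbb T^2)$, one can take $G_0=G$.*

The cyclic case of (2) gives the theorem of [GM1]; see Section 6. Combining (1) with the theorem of [GM2] quoted above gives the full classification in higher genus.

**Corollary C.** *Let $S$ have genus at least $2$ and let $f\in\mathrm{Homeo}_0(S)$. Then $f$ is*

* *hyperbolic if and only if its ergodic homological rotation set has nonempty interior;*
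* *elliptic if and only if $\sup_{n,x}d_\delta(x,\tilde f^nx)<\infty$ for some simple closed geodesic $\delta$;*
* *parabolic if and only if its ergodic homological rotation set has empty interior and this supremum is infinite for every $\delta$.*

**Corollary D.**

1. *Suppose that a group $G\le\mathrm{Homeo}(S)$ is a product $G_1G_2\cdots G_k$ of subgroups, and that each $G_i$ has bounded deviation from some $\delta_i$. Then a finite-index subgroup of $G$ has bounded deviation from a single $\delta$.*
2. *In genus at least $2$, let $f,g\in\mathrm{Homeo}_0(S)$ satisfy $\pi\circ f=g\circ\pi$, where $\pi$ is a continuous map homotopic to the identity. Then $f$ is elliptic if and only if $g$ is.*

Part (2) complements the invariance of translation length under cell-like semiconjugacies, proved in [FHL].

**Remark (the group structure is needed).** On the torus, let
$$\sigma(x,y)=(x+\sin2\pi y,\,y),\qquad \tau(x,y)=(x,\,y+\sin 2\pi x),\qquad g_n=\tau^n\sigma^n .$$
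The curve $\alpha=\{y=0\}$ and its image $g_n\alpha=\tau^n\alpha$ each meet $\{x=0\}$ once, so they are at distance at most $2$. Yet $\frac1n\tilde g_n([0,1]^2)$ converges to $[-1,1]^2$. Thus Theorem A fails for subsets in place of subgroups.

The non-ellipticity criterion in Section 3 of the arXiv version of [GM1] is proved by examining one iterate at a time, and that argument would apply to the $g_n$. It therefore appears to have a gap, in the lemma stating that two homotopic simple paths remain homotopic after a suitable point is removed. We use no result of [GM1], so our argument also gives an independent proof of their theorem.

### Method

We take limits of curves along ultrafilters. A limit of a bounded family of curves contains arbitrarily long arcs running along a closed geodesic or a proper subsurface. These arcs act as barriers. The proof is an induction on distance, modelled on the argument of Kobayashi [Ko] and Luo (see [MM]) that the classical curve graph is unbounded.

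We then apply Baire's theorem on a minimal $G$-invariant set of ultrafilters, as in the uniform boundedness principle. This gives barriers whose images under $G$ are uniformly thin, and such barriers force bounded deviation. The statement of Theorem A is analogous to Ivanov's theorem [Iv] that a subgroup of the mapping class group with no pseudo-Anosov element is finite or reducible.

## 2. Domains and limits of curves

We use standard facts about geodesic representatives and lifts of homeomorphisms; see [FM]. Write $\mathcal N_C(E)$ for the closed $C$-neighbourhood of $E\subset X$. It is convex if $E$ is convex. Diameters and neighbourhoods refer to $d$. If $1/A_\delta$ is the least distance between distinct $\delta$-lines, then
$$d_\delta(x,y)\le A_\delta\,d(x,y)+1. \tag{2.1}$$

### Domains

A *domain* $Y$ is either a reference geodesic or, in genus at least $2$, a component of the complement of a nonempty finite union of disjoint reference geodesics. There are countably many domains. In the first case put $\partial Y=Y$. In the second let $\partial Y$ be the frontier of $Y$.

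A *plaque over $Y$* is the closure of a component of the preimage of $Y$ in $X$. It is either a line or a convex set bounded by disjoint lines. The plaques over $Y$ form a single locally finite $\Gamma$-orbit. The stabiliser of a plaque acts cocompactly on it.

The *complexity* of $Y$ is $0$ if $Y$ is a geodesic. Otherwise it is one plus the maximal number of disjoint simple closed geodesics contained in the open set $Y$. If $P'\subsetneq P$ are plaques over $Y'$ and $Y$, then $Y'$ has smaller complexity than $Y$. This is clear if $P'$ is a line. Otherwise some boundary line of $P'$ lies in the interior of $P$, and it projects to a geodesic in $Y$ disjoint from $Y'$.

The group $\mathrm{Homeo}(S)$ acts on domains by straightening, $Y\mapsto h_*Y$, and this action preserves complexity. A lift $\tilde h$ of $h$ is a quasi-isometry of $X$. It sends a plaque $P$ over $Y$ to a set at finite Hausdorff distance from a plaque over $h_*Y$.

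In genus at least $2$ this last plaque is unique, and we denote it by $\tilde h_*P$. The map $\tilde h_*$ is induced by a homeomorphism of the circle at infinity. Hence it respects inclusions, and if $h_*\delta=\delta$ it preserves $d_\delta$-distances between $\delta$-lines.

### Ultrafilters

Let $\mathcal U$ be the compact Hausdorff space of ultrafilters on the set of all curves. Given $\omega\in\mathcal U$, a property holds for *almost every* (a.e.) $\beta$ if the set of curves having it belongs to $\omega$. For a fixed property, this is a clopen condition on $\omega$. The group $\mathrm{Homeo}(S)$ acts on $\mathcal U$ by homeomorphisms: a property holds $h\omega$-a.e. if and only if it holds for $h\beta$ for $\omega$-a.e. $\beta$.

An *arc of $\beta$* always means a compact subarc of a lift of $\beta$ to $X$. The set of arcs of $\beta$ is $\Gamma$-invariant. An arc of diameter at least $R>0$ has a subarc of diameter exactly $R$.

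Let $P$ be a plaque over $Y$ and $C$ a positive integer. Define $F(Y,C)\subset\mathcal U$ to be the set of $\omega$ such that

> for every $R$, a.e. $\beta$ has an arc of diameter at least $R$ contained in $\mathcal N_C(P)$.

This set is closed and does not depend on $P$. For each $h$, $Y$ and $C$ there is $C'$ with
$$hF(Y,C)\subset F(h_*Y,C'). \tag{2.2}$$

We say that $\omega$ *runs along* $Y$ if $\omega\in F(Y,C)$ for some $C$. Let $\mathcal Y(\omega)$ be the set, possibly empty, of domains of least complexity among those along which $\omega$ runs. By (2.2),
$$\mathcal Y(h\omega)=h_*\mathcal Y(\omega). \tag{2.3}$$

The next two lemmas produce domains along which an ultrafilter runs.

**Lemma 1 (cutting).** *Let $P$ be a plaque over $Y$ with nonempty interior and with stabiliser $H\le\Gamma$. Let $\mathcal W$ be a locally finite $H$-invariant family of complete geodesics, at least one of which meets the interior of $P$. Fix $C$. Call the sets $\overline V\cap\mathcal N_C(P)$, where $V$ is a component of $X\setminus\bigcup\mathcal W$, cells.*

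*Suppose there is $D$ such that, for every $R$, $\omega$-a.e. $\beta$ has an arc of diameter at least $R$ in the $D$-neighbourhood of some cell. Then $\omega$ runs along a domain of smaller complexity than $Y$.*

*Proof.* The cells form a locally finite family, and $H$ acts cocompactly on $\mathcal N_C(P)$. So there are finitely many $H$-orbits of cells, and the stabiliser $H_V$ of $V$ in $H$ acts cocompactly on the corresponding cell.

We claim that each cell lies in a bounded neighbourhood of a plaque $Q\subsetneq P$. If $H_V$ is trivial, the cell is compact, and any boundary line of $P$ will do. Otherwise let $Q$ be the convex hull of the limit set of $H_V$. The cell lies in a bounded neighbourhood of $Q$, and $Q\subset\overline V\cap P\subsetneq P$. It remains to see that $Q$ is a plaque.

If $Q$ misses the interior of $P$, it is a boundary line of $P$. If not, the convex set $V\cap\operatorname{int}P$ is a component of $\operatorname{int}P\setminus\bigcup\mathcal W$. It is the universal cover of a connected $\pi_1$-injective open subsurface of $Y$, whose fundamental group is the nontrivial finitely generated group $H_V$. Straighten the boundary curves of a compact core of this subsurface. This gives a domain, which is a geodesic if the core is an annulus, and $Q$ is a plaque over it. The claim follows.

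Hence there are a constant $C'$ and finitely many domains $Y_1,\dots,Y_m$, of smaller complexity than $Y$, such that each cell is within $C'$ of a plaque over some $Y_j$. For each $R$, the arcs in the hypothesis correspond to the same index $j$ for a.e. $\beta$. Some $j$ occurs for arbitrarily large $R$, and $\omega$ runs along that $Y_j$. ∎

**Lemma 2 (excursions).** *Fix $\omega$, $\delta$ and $N$. For each curve $\beta$, let $\mathcal A_\beta$ be a set of arcs of $\beta$ with $w_\delta\le N$. Suppose that, for every $R$, the set $\mathcal A_\beta$ contains an arc of diameter at least $R$ for a.e. $\beta$.*

*Then there is $D$ such that, for every $R$ and a.e. $\beta$, some member of $\mathcal A_\beta$ has a subarc $b$ with*
$$\operatorname{diam}b\ge R\quad\text{and}\quad b\subset\mathcal N_D(b\cap Q)\ \text{ for some $\delta$-region }Q.$$
*In particular, $\omega$ runs along some domain.*

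*Proof.* We may assume that $N$ is an integer. For each $a\in\mathcal A_\beta$, choose a region meeting $a$. Define the *level* of a region, relative to $a$, to be its distance in the dual tree from the chosen one. Then $a$ is covered by regions of level at most $N$.

Let $r_k(\beta)\in[0,\infty]$ be the supremum of the diameters of those subarcs of members of $\mathcal A_\beta$ that avoid all regions of level less than $k$, with $\sup\emptyset=0$. Put $r_k=\lim_\omega r_k(\beta)$. Then $r_0=\infty$ and $r_{N+1}=0$. Choose $k$ and $D$ with $r_k=\infty$ and $r_{k+1}<D<\infty$.

Fix $R>2D$. For a.e. $\beta$ we have $r_{k+1}(\beta)<D$, and there is a subarc $b$ of diameter at least $R$ avoiding the regions of level less than $k$. Being connected, $b$ meets at most one region $Q$ of level $k$. Each $x\in b$ lies on a subarc of $b$ that has diameter at least $D$ and is contained in $\mathcal N_D(\{x\})$. This subarc meets $Q$, because $r_{k+1}(\beta)<D$. Thus $b\subset\mathcal N_D(b\cap Q)$.

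In genus at least $2$, every region is a plaque over one of the at most two components of $S\setminus\delta$. On the torus, every region is within uniformly bounded distance of a $\delta$-line. This gives the last assertion. ∎

## 3. Barriers

Throughout this section, assume that
$$Y\in\mathcal Y(\omega)\quad\text{and}\quad\omega\in F(Y,C).$$

**Lemma 3 (barriers).** *Let $P$ be a plaque over $Y$, let $U,U'$ be distinct components of $X\setminus\mathcal N_C(P)$, and let $K\subset X$ be a closed ball.*

*(a) If $P$ is a line, every arc in $\mathcal N_C(P)$ of sufficiently large diameter has a translate under the stabiliser of $P$ that meets every path in $K$ from $U$ to $U'$.*

*(b) In all cases, for every $R$ there is $R'$ such that a.e. $\beta$ has an arc $a\subset\mathcal N_C(P)$, with $R\le\operatorname{diam}a\le R'$, that meets every path in $K$ from $U$ to $U'$.*

*Proof.* If $P$ is a line, let $\lambda$ be a complete geodesic perpendicular to it. Otherwise let $\lambda$ be the complete geodesic perpendicular to the two boundary lines of $P$ facing $U$ and $U'$. In both cases $\lambda$ has one end in $U$ and the other in $U'$, and $\mathcal N_r(\lambda)\cap\mathcal N_s(P)$ is compact for all $r,s$.

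Choose a closed ball $K^+\supset K$ such that each point of $K\cap U$ can be joined to $\lambda$ within $K^+\cap U$, and likewise for $U'$. Choose $r>R$ with $K^+\subset\mathcal N_r(\lambda)$. Call an arc *transversal* if it lies in $\mathcal N_C(P)$ and its endpoints lie outside $\mathcal N_r(\lambda)$, on opposite sides of $\lambda$. A transversal arc has diameter greater than $R$.

*Step 1: a transversal arc $a$ meets every path $\eta\subset K$ from $U$ to $U'$.* Extend $\eta$, within $U$ and $U'$, to a path $\eta^+\subset K^+$ with endpoints $u\in\lambda\cap U$ and $u'\in\lambda\cap U'$. These endpoints are not on $a$. Since $a\cap\lambda\subset[u,u']$, the mod $2$ intersection number of $a$ with $[u,u']$ is $1$. The paths $\eta^+$ and $[u,u']$ are homotopic relative to their endpoints in $K^+$, which misses the endpoints of $a$. So $a$ meets $\eta^+$. As $a$ misses $U\cup U'$, it meets $\eta$.

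*Step 2: the case of a line.* If $P$ is a line, an arc in $\mathcal N_C(P)$ of large diameter has a long orthogonal projection to $P$. The stabiliser of $P$ is cocompact on $P$, so some translate of the arc contains a transversal subarc. This proves (a). Taking arcs of $\beta$ of one fixed large diameter proves (b) in this case.

*Step 3: the case of nonempty interior.* It suffices to find $R'$ such that a.e. $\beta$ has a transversal arc of diameter at most $R'$. Suppose there is no such $R'$.

Let $H$ be the stabiliser of $P$ and put $\mathcal W=H\lambda$. This family is locally finite, because $\lambda\cap\mathcal N_s(P)$ is compact for every $s$. Put
$$D=\operatorname{diam}\big(\mathcal N_r(\lambda)\cap\mathcal N_C(P)\big),$$
and fix $R'>2D$. Almost every $\beta$ has an arc $a\subset\mathcal N_C(P)$ of diameter exactly $R'$, and has no transversal arc of diameter at most $R'$. Translating by $H$, we obtain:

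> $(*)$ No $w\in\mathcal W$ has points of $a\setminus\mathcal N_r(w)$ on both of its sides.

Choose $p,q\in a$ with $d(p,q)=R'$, and let $z\in\mathcal N_C(P)$ be the midpoint of $[p,q]$. We claim:

> $(**)$ If $W$ is a closed half-plane bounded by some $w\in\mathcal W$, and $z\in W$, then $a\subset\mathcal N_r(W)$.

Suppose not, and let $W'$ be the other closed half-plane. By $(*)$, $a\subset\mathcal N_r(W')$. By convexity $z\in\mathcal N_r(W')$, and so $z\in\mathcal N_r(w)$. Since $d(z,p)=d(z,q)>D$, neither $p$ nor $q$ lies in $\mathcal N_r(w)$. Hence both lie in the interior of $W'$, and so does $z$. This contradiction proves $(**)$.

The point $z$ lies on no $w\in\mathcal W$. Otherwise $(**)$ would give $a\subset\mathcal N_r(w)$, and so $R'\le D$. Let $V$ be the component of $X\setminus\bigcup\mathcal W$ containing $z$. For $x\in a\setminus V$, let $y$ be the first point of $[z,x]$ that lies on a line $w\in\mathcal W$. Then $y\in\overline V\cap\mathcal N_C(P)$. By $(**)$, $x\in\mathcal N_r(w)$, and hence $d(x,y)\le D$.

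Thus $a$ lies in the $D$-neighbourhood of a cell. The constant $D$ does not depend on $R'$, so Lemma 1 contradicts $Y\in\mathcal Y(\omega)$. ∎

Now fix a reference geodesic $\delta\subset\partial Y$, and put
$$L=A_\delta C+3,\qquad N=2L+4. \tag{3.1}$$
These constants depend only on $\delta$ and $C$, and not on $\omega$.

Say that a $\delta$-line $\ell$ is *well between* $x$ and $y$ if it separates them and is at $d_\delta$-distance at least $L$ from each. Such a line exists whenever $d_\delta(x,y)\ge 2L+1$.

Every $\delta$-line $\ell$ is contained in some plaque $P$ over $Y$. This plaque lies in a $\delta$-region. By (2.1), every point of $\mathcal N_C(P)$ is at $d_\delta$-distance less than $L$ from $\ell$. Consequently,
$$\ell\text{ is well between }x\text{ and }y\ \Longrightarrow\ x,y\text{ lie in distinct components of }X\setminus\mathcal N_C(P). \tag{3.2}$$

**Lemma 4 (trapping).** *For every $R$, a.e. $\beta$ has the following property. If $\eta$ is a path in $X$ of diameter at most $R$, and $\eta$ either avoids all lifts of $\beta$ or is an arc of $\beta$, then $w_\delta(\eta)\le N$.*

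*Proof.* Choose a closed ball $K$ containing a $\Gamma$-translate of every set of diameter at most $R$. There are only finitely many triples $(P,U,U')$ as in Lemma 3 such that $K$ meets both $U$ and $U'$. So a.e. $\beta$ has a barrier arc for each of these triples.

By (3.2), a path in $K$ of width at least $2L+1$ has a subpath from $U$ to $U'$ for one of these triples. It therefore meets a lift of $\beta$. Hence paths of diameter at most $R$ that avoid the lifts of $\beta$ have width less than $2L+1$.

Every curve has an annular neighbourhood. So an arc of $\beta$ is a uniform limit of paths that avoid the lifts of $\beta$. Apply the first case with $R+1$ in place of $R$, and use (2.1). The width of the arc is at most $(2L+1)+3=N$. ∎

## 4. Limits of bounded families of curves

**Lemma 5.** *For every $\omega\in\mathcal U$, the set $\mathcal Y(\omega)$ is finite.*

*Proof.* Let $Y,Y'\in\mathcal Y(\omega)$. Suppose that geodesics $\delta\subset\partial Y$ and $\delta'\subset\partial Y'$ cross. Choose $C'$ with $\omega\in F(Y',C')$, and a plaque $P'$ over $Y'$. By Lemma 4, applied to $Y$ and $\delta$, there is $N$ such that, for every $R$, a.e. $\beta$ has an arc in $\mathcal N_{C'}(P')$ of diameter $R$ with $w_\delta\le N$.

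If $P'$ is a line, it crosses $\delta$-lines periodically, and crosses each at most once. Then subsets of $\mathcal N_{C'}(P')$ with $w_\delta\le N$ have bounded diameter, a contradiction.

Otherwise some $\delta$-line meets the interior of $P'$. Apply Lemma 2 to the arcs in $\mathcal N_{C'}(P')$ with $w_\delta\le N$. It gives arcs of arbitrarily large diameter in the $D$-neighbourhoods of sets $Q\cap\mathcal N_{C'}(P')$, where $Q$ is a $\delta$-region. These sets are the cells for the family of all $\delta$-lines. Lemma 1 now contradicts $Y'\in\mathcal Y(\omega)$.

Thus the boundary geodesics of the members of $\mathcal Y(\omega)$ are pairwise disjoint or equal. So there are finitely many of them, and they bound only finitely many domains. ∎

**Proposition 6.** *If $\omega$ contains a bounded subset of $\mathcal C^\dagger(S)$, then $\mathcal Y(\omega)\ne\emptyset$.*

*Proof.* Fix a curve $\alpha$. We show by induction on $n$ that an ultrafilter containing the ball of radius $n$ about $\alpha$ runs along some domain. For $n=0$ the ultrafilter is principal, and it runs along the reference geodesic isotopic to $\alpha$.

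For the inductive step, we may assume that a.e. $\beta$ is at distance exactly $n$ from $\alpha$. For each such $\beta$, choose an adjacent curve $p(\beta)$ at distance $n-1$ from $\alpha$. By induction, the image ultrafilter $p_*\omega$ runs along some domain. Apply Lemma 4 to $p_*\omega$ and a member of $\mathcal Y(p_*\omega)$. We obtain $\delta$ and $N$ with the following property: for every $R$ and $\omega$-a.e. $\beta$, each path of diameter at most $R$ that avoids the lifts of $p(\beta)$ has $w_\delta\le N$.

Let $s(\beta)$ be the supremum of the diameters of the arcs of $\beta$ that avoid the lifts of $p(\beta)$. Suppose first that $\lim_\omega s(\beta)=\infty$. Then, for every $R$, a.e. $\beta$ has an arc of diameter $R$ with $w_\delta\le N$. By Lemma 2, $\omega$ runs along some domain.

Otherwise there is $s_0<\infty$ with $s(\beta)\le s_0$ for a.e. $\beta$. Such a $\beta$ is not disjoint from $p(\beta)$. So $S$ is the torus, and the two curves meet exactly once. A lift of $\beta$ is then the union of the translates of an arc of diameter at most $s_0$ by the multiples of a primitive vector $v_\beta\in\mathbb Z^2$, with $|v_\beta|\le s_0$. The vector $v_\beta$ is the same for a.e. $\beta$, and $\omega$ runs along the reference geodesic in that direction. ∎

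## 5. Bounded orbits imply bounded deviation

Assume that $G\le\mathrm{Homeo}(S)$ has bounded orbits in $\mathcal C^\dagger(S)$. The constant in (2.2) depends on $h$. We first remove this dependence for a well-chosen ultrafilter.

**Proposition 7.** *There are $\omega\in\mathcal U$, a domain $Y$ with finite $G$-orbit, and a constant $C$, such that*
$$Y\in\mathcal Y(h\omega)\quad\text{and}\quad h\omega\in F(Y,C)$$
*for every $h\in G$ with $h_*Y=Y$.*

*Proof.* Fix a curve $\alpha$. The ultrafilters containing the orbit $G\alpha$ form a nonempty compact $G$-invariant set. By Zorn's lemma, this set contains a minimal nonempty closed $G$-invariant set $M$.

The sets $F(Y,C)\cap M$ are closed, and there are countably many of them. Their frontiers in $M$ are nowhere dense. By Baire's theorem, some $\omega\in M$ lies on none of these frontiers.

By Lemma 5 and Proposition 6, the set $\mathcal Y=\mathcal Y(\omega)$ is finite and nonempty. Choose $C_0$ with $\omega\in F(Y',C_0)$ for all $Y'\in\mathcal Y$. By the choice of $\omega$, it has an open neighbourhood $O$ in $M$ with
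$$O\subset\bigcap_{Y'\in\mathcal Y}F(Y',C_0).$$
By minimality the translates of $O$ cover $M$. By compactness, $M=g_1O\cup\dots\cup g_kO$ for some $g_1,\dots,g_k\in G$.

Any $h\in G$ can therefore be written as $h=g_iu$ with $u\omega\in O$. The ultrafilter $u\omega$ runs along every member of $\mathcal Y$. By (2.3), $\mathcal Y(u\omega)=u_*\mathcal Y$, and the members of this set have the same complexity as those of $\mathcal Y$. Hence $\mathcal Y\subset u_*\mathcal Y$. Since $\mathcal Y$ is finite, $u_*\mathcal Y=\mathcal Y$. Thus $h_*\mathcal Y=(g_i)_*\mathcal Y$, and every member of $\mathcal Y$ has finite $G$-orbit.

Fix $Y\in\mathcal Y$, and suppose that $h_*Y=Y$. Then $Y\in\mathcal Y(h\omega)$ by (2.3). The domain $Y'=u_*Y$ belongs to $\mathcal Y$ and satisfies $(g_i)_*Y'=Y$. By (2.2),
$$h\omega\in g_iF(Y',C_0)\subset F(Y,C).$$
There are only finitely many pairs $(i,Y')$, so $C$ can be chosen independently of $h$. ∎

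### Proof of (1)$\Rightarrow$(2) in Theorem A

Take $\omega$, $Y$ and $C$ from Proposition 7, and a reference geodesic $\delta\subset\partial Y$. Put
$$G_0=\{h\in G:\ h_*Y=Y,\ h_*\delta=\delta\}.$$
This subgroup has finite index and contains $G\cap\mathrm{Homeo}_0(S)$. Let $L$ and $N$ be given by (3.1). We prove that
$$w_\delta(h^{-1}\delta)\le 2N+2L+6\qquad\text{for all }h\in G_0. \tag{5.1}$$

Fix $h\in G_0$ and a lift $\tilde h$. Apply Lemma 4 to $h\omega$. Since $\tilde h$ is a quasi-isometry, we obtain:

> $(\dagger)$ For every $R'$ and $\omega$-a.e. $\beta$, every arc $a$ of $\beta$ with $\operatorname{diam}a\le R'$ satisfies $w_\delta(\tilde ha)\le N$.

Let $\ell$ be a $\delta$-line. Let $x,y\in\tilde h^{-1}(\ell)$, and let $\eta$ be the subarc of $\tilde h^{-1}(\ell)$ joining them. We may assume that $d_\delta(x,y)\ge2L+1$. Let $\ell_1$ and $\ell_2$ be the first and last $\delta$-lines well between $x$ and $y$. Then
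$$d_\delta(x,y)\le d_\delta(\ell_1,\ell_2)+2L+2 .$$
So it suffices to prove that $d_\delta(\ell_1,\ell_2)\le2N+4$. We will apply Lemma 3 to $\omega$, with a ball $K$ containing $\eta$.

**Genus one.** Here $Y=\delta$. Let $\varphi$ be a primitive integral linear form such that the $\delta$-lines are the sets $\varphi^{-1}(n)$, $n\in\mathbb Z$. There is $B\in GL_2(\mathbb Z)$ with $\tilde h(z+v)=\tilde h(z)+Bv$ for all $v\in\mathbb Z^2$. Since $h_*\delta=\delta$, we have $\varphi\circ B=\pm\varphi$.

Fix a large $R'$. Since $\omega\in F(\delta,C)$, property $(\dagger)$ gives an arc $a\subset\mathcal N_C(\ell_1)$ of diameter $R'$ with $w_\delta(\tilde ha)\le N$. By (3.2) and Lemma 3(a), there are $v_1,v_2\in\mathbb Z^2$ such that $\ell_1+v_j=\ell_j$ and $a+v_j$ meets $\eta$, for $j=1,2$.

Then $\tilde ha$ meets both $\ell-Bv_1$ and $\ell-Bv_2$. Therefore
$$d_\delta(\ell_1,\ell_2)=|\varphi(v_2-v_1)|=|\varphi(Bv_2-Bv_1)|\le w_\delta(\tilde ha)\le N .$$

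**Genus at least two.** The map $\tilde h_*$ preserves $d_\delta$-distances between $\delta$-lines. So it suffices to prove that $d_\delta(\ell,\tilde h_*\ell_j)\le N+2$ for $j=1,2$.

Suppose this fails for some $j$. Let $P\supset\ell_j$ be a plaque over $Y$. Put $\ell'=\tilde h_*\ell_j$ and $P'=\tilde h_*P$, so that $P'$ is a plaque over $Y$ containing $\ell'$. Choose $E$, which may depend on $h$, with
$$\tilde h(\mathcal N_C(P))\subset\mathcal N_E(P').$$

Let $m$ be the $\delta$-line between $\ell'$ and $\ell$ with $d_\delta(\ell',m)=2$. Then $d_\delta(m,\ell)>N$. Let $W$ be the closed half-plane bounded by $m$ that contains $\ell$. Every point of $P'$ is within $d_\delta$-distance $1$ of $\ell'$, so $P'$ is disjoint from $W$.

The set $W\cap\mathcal N_E(P')$ is bounded. To see this, let $m'$ be the boundary line of $P'$ facing $W$, with $m'=P'$ if $P'$ is a line. Every segment from $W$ to $P'$ meets both $m$ and $m'$. Hence
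$$W\cap\mathcal N_E(P')\subset\mathcal N_E(m)\cap\mathcal N_E(m').$$
The lines $m$ and $m'$ are distinct lifts of closed geodesics. They have no common ideal endpoint, so the right-hand side is bounded.

Choose $R$ larger than the diameter of $\tilde h^{-1}(W\cap\mathcal N_E(P'))$. By (3.2) and Lemma 3(b), there is $R'$ such that a.e. $\beta$ has an arc $a\subset\mathcal N_C(P)$ that meets $\eta$ and satisfies $R\le\operatorname{diam}a\le R'$. By $(\dagger)$, we can choose such an arc with $w_\delta(\tilde ha)\le N$.

The arc $\tilde ha$ meets $\ell$, and $d_\delta(\ell,m)>N$. So $\tilde ha$ misses $m$, and it lies in $W\cap\mathcal N_E(P')$. This contradicts the choice of $R$.

This proves (5.1). Hence $G_0$ has bounded deviation from $\delta$. ∎

## 6. The converse and the corollaries

The converse rests on a known surgery estimate; compare [BHMMW, Lemma 4.5] and [GM2, Lemma 18]. We include a proof.

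**Lemma 8.** *If $\beta$ is isotopic to $\delta$ and $w_\delta(\beta)\le n$, with $n\in\mathbb N$, then $\delta$ and $\beta$ are at distance at most $n+6$ in $\mathcal C^\dagger(S)$.*

*Proof.* In a thin annular neighbourhood of $\beta$, choose a smooth curve $\beta'$ disjoint from $\beta$ and transverse to $\delta$. By (2.1) we may assume that $w_\delta(\beta')\le n+3$. Fix a lift $b$ of $\beta'$.

Let $\gamma$ be a smooth curve isotopic to $\delta$ and transverse to $\beta'$. In the tree dual to the lifts of $\gamma$, let $t(\gamma)$ be the subtree formed by the regions and lines that $b$ meets. Then $\operatorname{diam}t(\delta)\le n+3$. If $t(\gamma)$ has no edge, $\gamma$ is disjoint from $\beta'$.

Suppose that $t(\gamma)$ has finite positive diameter. Let $Q$ be a region that is a leaf of $t(\gamma)$, and let $\ell$ be its edge. Every component of $b\cap Q$ is a compact arc with both endpoints on $\ell$. Its projection therefore cuts off a disc from the surface obtained by cutting $S$ along $\gamma$.

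Co-orient $\gamma$. The discs so obtained on its positive side are finite in number, and any two are nested or disjoint. Push $\gamma$ slightly to its positive side and across the maximal such discs. The new curve is disjoint from $\gamma$. Its subtree has no new edges, and it has lost every edge leading to a leaf on the positive side. Now do the same on the negative side.

After these two steps, every terminal edge of $t(\gamma)$ has disappeared. So the diameter has dropped by at least $2$, or has become $0$. Starting from $\delta$, we reach a curve disjoint from $\beta'$ in at most $n+4$ steps. Two more steps lead to $\beta$. ∎

**Proof of (2)$\Rightarrow$(1) in Theorem A.** By Lemma 8, the orbit $G_0\delta$ is bounded. The orbit $G\delta$ is a finite union of isometric images of it. As $\mathcal C^\dagger(S)$ is connected, $G\delta$ is bounded, and hence so is every orbit. ∎

**Proof of Corollary B(1).** If $d_\delta(x,\tilde gx)\le n$ for all $x$, then $w_\delta(g\delta)\le2n$. By Theorem A, it remains to show that $w_\delta(g\delta)\le n$ implies $d_\delta(x,\tilde gx)\le n+2$ for all $x$.

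Let $\ell$ be any $\delta$-line. The line $\tilde g\ell$ has the same ideal endpoints as $\ell$, so no other $\delta$-line separates the two. Hence every point of $\tilde g\ell$ is within $d_\delta$-distance $n+1$ of $\ell$.

Suppose that $d_\delta(x,\tilde gx)>n+2$. Then some $\delta$-line $\ell$ separates $x$ from $\tilde gx$ and satisfies $d_\delta(\ell,\tilde gx)>n+1$. Consider the geodesic ray from $\tilde gx$ that moves perpendicularly away from $\ell$. The function $d_\delta(\ell,\cdot)$ does not decrease along this ray, so the ray misses $\tilde g\ell$. Its preimage under $\tilde g$ starts at $x$, misses $\ell$, and converges to an ideal point strictly on the other side of $\ell$. This is impossible. ∎

**Proof of Corollary B(2).** We may take $v$ primitive. Put $\varphi=\langle\cdot,v\rangle$, and let $\delta$ be the reference geodesic whose lifts are the lines $\varphi^{-1}(n)$, $n\in\mathbb Z$. Put $\psi_g=\varphi\circ\tilde g-\varphi$.

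The function $\psi_g$ is bounded exactly when the linear part of $g$ preserves $\varphi$, and it is then $\mathbb Z^2$-periodic. This condition defines a subgroup of index at most $2$ in any group preserving the isotopy class of $\delta$.

For such a $g$, let $[s,t]$ be the range of $\varphi$ on $\tilde g(\varphi^{-1}(0))$. Then $t-s$ differs from $w_\delta(g\delta)$ by at most $1$. The strip $0\le\varphi\le1$ is mapped into the strip $s\le\varphi\le t+1$, so $\psi_g$ takes its values in $[s-1,t+1]$. Hence
$$|\operatorname{osc}\psi_g-w_\delta(g\delta)|\le3,$$
and the assertion follows from Theorem A. ∎

**The cyclic case on the torus.** Suppose that the linear part of $f$ preserves $\varphi$. Let $\mu$ be an $f$-invariant probability measure, and put $\rho=\int\psi_f\,d\mu$. Then $\int\psi_{f^n}\,d\mu=n\rho$, so
$$|\langle\tilde f^nx-x,v\rangle-n\rho|\le\operatorname{osc}\psi_{f^n}.$$
Thus a torus homeomorphism is elliptic if and only if some positive power has bounded deviation in a rational direction, in the sense of [GM1]. No power is needed when $f$ is isotopic to the identity or to a Dehn twist, because a linear form preserved by a positive power of a unipotent matrix is preserved by the matrix itself.

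**Proof of Corollary C.** The first item is the theorem of [GM2]. The second is Corollary B(1) for $G=\langle f\rangle$. The third follows from the first two. ∎

**Proof of Corollary D.** (1) Each $G_i$ has bounded orbits by Theorem A. By the triangle inequality, so does $G=G_1\cdots G_k$. Apply Theorem A again.

(2) Let $\tilde\pi$ be the lift of $\pi$ that commutes with $\Gamma$. It is surjective and at bounded distance from the identity. The maps $\tilde\pi\tilde f$ and $\tilde g\tilde\pi$ lift the same map and both commute with $\Gamma$. They are therefore equal, since $\Gamma$ has trivial centre. By (2.1), the quantities $d_\delta(x,\tilde f^nx)$ and $d_\delta(\tilde\pi x,\tilde g^n\tilde\pi x)$ differ by an amount bounded independently of $x$ and $n$. Apply Corollary B(1). ∎

## References

[BHMMW] J. Bowden, S. Hensel, K. Mann, E. Militon, R. Webb, *Rotation sets and actions on curves*, Adv. Math. 408 (2022); arXiv:2104.11217.

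[BHW] J. Bowden, S. Hensel, R. Webb, *Quasi-morphisms on surface diffeomorphism groups*, J. Amer. Math. Soc. 35 (2022), 211–231.

[FHL] F. Fanoni, S. Hensel, F. Le Roux, *Approximating stable translation lengths on fine curve graphs*, arXiv:2601.03412.

[FM] B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton University Press, 2012.

[GM1] P.-A. Guihéneuf, E. Militon, *Parabolic isometries of the fine curve graph of the torus*, arXiv:2302.08184.

[GM2] P.-A. Guihéneuf, E. Militon, *Hyperbolic isometries of the fine curve graph of higher genus surfaces*, Comment. Math. Helv. (2026), DOI 10.4171/CMH/614; arXiv:2311.01087.

[GT1] P.-A. Guihéneuf, F. A. Tal, *Bounded deviations in higher genus I: closed geodesics*, arXiv:2511.14222.

[GT2] P.-A. Guihéneuf, F. A. Tal, *Bounded deviations in higher genus II: minimal laminations*, arXiv:2511.14226.

[Iv] N. V. Ivanov, *Subgroups of Teichmüller modular groups*, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

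[Ko] T. Kobayashi, *Heights of simple loops and pseudo-Anosov homeomorphisms*, in *Braids*, Contemp. Math. 78 (1988), 327–338.

[MM] H. Masur, Y. Minsky, *Geometry of the complex of curves I: Hyperbolicity*, Invent. Math. 138 (1999), 103–149.
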